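```latex
\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{A flux bound for the multiplicity of every eigenvalue of a
magnetic Schr\"odinger operator on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the multiplicity of the $j$-th eigenvalue of a magnetic
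Schr\"odinger operator on a compact oriented surface is bounded in terms
of $j$, the genus $g$ and the total absolute flux $\Phi$ alone. The bound
is $(2+\varepsilon)\Phi+C_\varepsilon j^9(g+1)^3$, for every smooth metric
and every smooth scalar potential, and its linear growth in $\Phi$ is
optimal. It follows from an estimate for the degree of an isolated zero of
an eigenfunction, which is asymptotically sharp in $\Phi$ and takes the
place of Courant's nodal domain theorem.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper deals with the degeneracy of the energy levels of a charged
particle on a surface. When there is no magnetic field, the multiplicity of
the $j$-th eigenvalue is bounded in terms of $j$ and of the topology,
whatever the metric and the potential. This was discovered by Cheng
\cite{Ch76}. His bounds were improved by Besson \cite{Be80}, Nadirashvili
\cite{Na88} and S\'evennec \cite{Se02}; see \cite{Ko14} for singular
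potentials. Our purpose is to prove a theorem of this kind for an arbitrary
magnetic field.

Let $M$ be a compact connected oriented Riemannian surface of genus $g$,
with or without boundary. Let $L$ be a Hermitian line bundle over $M$ with
a unitary connection $\nabla$. Locally $\nabla=d-iA$, and $B=dA$ is the
magnetic field. Given a real potential $V$, we consider the eigenvalue
problem
\begin{equation}
  \label{eq:eigen}
  \nabla^*\nabla u+Vu=\lambda u\quad\hbox{in }M,
\end{equation}
with Dirichlet or Neumann conditions on $\partial M$. All the data are
smooth. We list the eigenvalues as $\lambda_1\leq\lambda_2\leq\dots$, with
repetitions, and call $m_j$ the multiplicity of $\lambda_j$. The
\textit{total flux} is
\begin{equation}
  \label{eq:flux}
  \Phi=\frac{1}{2\pi}\Big(\int_M|B|+\sum_l|\vartheta_l|\Big),
\end{equation}
where $e^{i\vartheta_l}$, $\vartheta_l\in(-\pi,\pi]$, are the holonomies
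along the components of $\partial M$.

Colin de Verdi\`ere and Torki \cite{CT93} showed that already $m_1$ can be
arbitrarily large on the sphere; see also Besson, Colbois and Courtois
\cite{BCC98}. A bound must therefore involve the field. Erd\H{o}s
\cite{Er02} estimated $m_1$ in terms of $\int_M|B|$, and gave examples on
the trivial bundle in which the two quantities are comparable. His bound is
deduced from an estimate of the size of $\lambda_1$, so it is tied to the
given metric and potential. For $B=0$ and half-integer circulations in a
plane domain, the operator has a real structure, and nodal lines give
bounds for $m_1$ that do not depend on $V$ \cite{HHOO99}.

These works leave open whether Cheng's theorem survives when the flux is
added to the list of parameters. We prove that it does. For every
$\varepsilon>0$ and every $j\geq1$,
\begin{equation}
  \label{eq:intro-mult}
  m_j\leq(2+\varepsilon)\Phi+C_\varepsilon\,j^9(g+1)^3,
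\end{equation}
where $C_\varepsilon$ depends on $\varepsilon$ only
(Theorem \ref{theo:mult}). The main step is to show that an isolated
interior zero of an eigenfunction associated with $\lambda_j$ has degree at
most
\begin{equation}
  \label{eq:intro-deg}
  \max\big\{(1+\varepsilon)\Phi,\ C_\varepsilon\,j^9(g+1)^3\big\}
\end{equation}
in absolute value (Theorem \ref{theo:degree}). The coefficient of $\Phi$
cannot be smaller than $1$ in either estimate. We do not expect the
exponents of $j$ and $g$ to be optimal.

The classical proofs count the nodal domains around a zero of high order. A
complex eigenfunction has in general only isolated zeros, or vortices, and
no nodal domains. We obtain test functions instead by changing the phase so
as to remove vortices, without increasing the phase gradient anywhere. On a
fine graph this is a network flow problem, which we treat by the duality
between flows and cuts \cite{FF62} and by the flatness theorem for lattices
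\cite{BLPS99}. A zero whose degree exceeds the flux makes such a removal
gain energy. If the gain is spread over many scales of energy, different
scales give almost orthogonal test functions. If it is concentrated at one
scale, we cut one test function into many with disjoint supports, in the
spirit of \cite{Kr93}. The cutting uses the separators and layers of Lipton
and Tarjan \cite{LT79}, Baker \cite{Ba94} and Eppstein \cite{Ep00}.

Section \ref{sec:notation} fixes the notation, and Section \ref{sec:model}
transfers the problem to a graph. The removal of vortices is carried out in
Section \ref{sec:removal}, and the cutting in Section \ref{sec:partition}.
We prove \eqref{eq:intro-deg} in Section \ref{sec:degree} and
\eqref{eq:intro-mult} in Section \ref{sec:mult}. The Appendix justifies the
passage from the graph back to the surface.

\section{Notation}
\label{sec:notation}

Let $\widehat M$ be the closed surface of genus $g$ obtained by attaching a
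disk to each component of $\partial M$. The \textit{degree} of an isolated
interior zero of a section $u$ is the winding number of $u$ along a small
circle around it, in a local trivialization. For $\lambda=\lambda_j$ we set
\begin{equation*}
  Q(\psi,\chi)=\int_M\langle\nabla\psi,\nabla\chi\rangle
  +(V-\lambda)\langle\psi,\chi\rangle,\qquad Q(\psi)=Q(\psi,\psi).
\end{equation*}
The domain of $Q$ is $H^1_0$ or $H^1$, according to the boundary condition.
Hermitian forms are antilinear in the first argument. By the min-max
principle, $Q$ is not negative definite on any subspace of dimension $j$.

Let $G$ be a finite connected graph embedded in $\widehat M$, whose faces
are open disks. We orient each edge. A \textit{flow} is a real function $x$
on the edges. For a face $F$, and for a function $p$ on the faces, we write
\begin{equation*}
  \dv x(F)=\sum_{e\in\partial F}\pm x(e),\qquad
  \delta p(e)=p(\hbox{left of }e)-p(\hbox{right of }e),
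\end{equation*}
with the sign $+$ when $F$ is on the left of $e$. An edge having $F$ on
both sides occurs twice in $\partial F$. Thus $x$ is a flow on the dual
graph, and $\langle x,\delta p\rangle=\langle\dv x,p\rangle$. We identify a
path $\gamma$ in $G$ with an integer function on the edges, so that
$\langle x,\gamma\rangle$ is the signed sum of $x$ along $\gamma$. A
nonnegative function on edges or faces is extended to sets by summation.

The constants $C_0,C_1,\dots$ are absolute. Constants denoted by $C$ may
depend on the operator and on the eigenfunction, but not on the mesh size
$h$ introduced below. They do not enter the final estimates.

\section{The discrete model}
\label{sec:model}

In Sections \ref{sec:model}--\ref{sec:degree}, $u$ is an eigenfunction
associated with $\lambda=\lambda_j$, and $z_0$ is an isolated interior zero
of $u$ of degree $\pm k$, $k\geq1$.

Fix a smooth triangulation of $M$ such that each closed triangle lies in an
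isothermal chart and $z_0$ is interior to a triangle. Inside that triangle,
fix a closed coordinate square $D$ centered at $z_0$ and containing no
other zero of $u$. For small $h>0$, draw in each triangle the coordinate
grid of mesh $h$. We translate the grid so that its lines avoid $z_0$ and
the corners, and are transversal to the sides. Let $G=G_h$ be the union of
these grids and of the sides of the triangles. Its faces in $\widehat M$
are the attached disks and disks of diameter at most $Ch$. Let $F_0$ be the
face containing $z_0$.

By Sard's theorem there is a smooth section $u_h$ with no zeros on $G$,
such that $u_h=u$ in $D$ and $\|u_h-u\|_{C^1}\leq h$. We parametrize the
grid edges by Euclidean arc length $s$ in their chart, and the other edges
by Riemannian arc length. A prime denotes $d/ds$. On $G$ we define
\begin{equation*}
  \rho=|u_h|^2,\qquad v=\im\frac{\nabla_su_h}{u_h},\qquad
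  d\sigma=\begin{cases}h\,ds&\hbox{on the grid edges},\\
  0&\hbox{on the other edges}.\end{cases}
\end{equation*}
To each edge we attach a flow, a capacity and a weight:
\begin{equation*}
  f(e)=\frac1{2\pi}\int_ev\,ds,\qquad
  c(e)=\frac1{2\pi}\int_e|v|\,ds,\qquad
  \nu(e)=\int_e\rho v^2\,d\sigma .
\end{equation*}
After subdividing the edges, we may assume $c(e)\leq1$. Since
$\rho v^2\leq|\nabla_su_h|^2\leq C$, there is $w_0>0$, independent of $h$,
such that
\begin{equation}
  \label{eq:weights}
  \nu(e)\leq Ch^2,\qquad\sum_e\nu(e)\leq w_0 .
\end{equation}

For a face $F\subset M$ let $\beta(F)=\frac1{2\pi}\int_FB$. Locally
$v\,ds=d\arg u_h-A$, so that $\dv f(F)+\beta(F)$ is the winding number of
$u_h$ along $\partial F$. For an attached disk the same sum is an integer
if we take $\beta(F)=\pm\vartheta_l/2\pi$, with the appropriate sign. Hence
\begin{equation}
  \label{eq:quant}
  \dv f(F)+\beta(F)\in\Z\quad\hbox{for every face }F,\qquad
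  \sum_F|\beta(F)|\leq\Phi .
\end{equation}

For Lipschitz functions on $G$ we introduce the Hermitian form
\begin{equation}
  \label{eq:I}
  I(\phi,\chi)=\int_G\rho\big(\overline{\phi'}\chi'
  -iv(\overline\phi\chi'-\overline{\phi'}\chi)\big)\,d\sigma .
\end{equation}
The corresponding quadratic form is
\begin{equation}
  \label{eq:I2}
  I(\phi)=\int_G\rho\big(|\phi'|^2+2v\im(\overline\phi\phi')\big)d\sigma
  =\int_G\rho\big(|\phi'+iv\phi|^2-v^2|\phi|^2\big)d\sigma .
\end{equation}
It is the discrete counterpart of $Q(u\phi)$. We call a Lipschitz function
$\phi:G\to\C$ \textit{admissible} if $|\phi|\leq4$ and $|\phi'|\leq4|v|$
almost everywhere on every edge. The eigenvalue equation will be used only
through the next proposition, which is proved in the Appendix.

\begin{prop}
\label{prop:approx}
\begin{enumerate}[i)]
\item The supremum $\epsilon_h$ of $\big|\int_G\rho v\phi'\,d\sigma\big|$
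over all admissible $\phi$ tends to zero as $h\to0$.
\item Let $\varkappa>0$. If $h$ is small enough, there are no admissible
functions $\phi_1,\dots,\phi_j$ such that
$I(\sum_ia_i\phi_i)\leq-\varkappa|a|^2$ for every $a\in\C^j$.
\end{enumerate}
\end{prop}

We now describe the regions in which the phase will be modified.

\begin{definition}
A \textit{patch} $S$ consists of a set of faces $\cF(S)$ containing $F_0$,
and of a set of edges $\cE(S)$, each having both sides in $\cF(S)$. We set
\begin{gather*}
  \mu_S(F)=|\beta(F)|+\sum_{e\in\partial F,\ e\notin\cE(S)}c(e),\\
  \kappa(S)=\sum_{F\in\cF(S)}\mu_S(F),\qquad\nu(S)=\nu(\cE(S)).
\end{gather*}
We write $S'\subset S$ when both the faces and the edges of $S'$ belong to
$S$.
\end{definition}

The patch made of all faces and all edges has $\kappa\leq\Phi$. On the
other hand, a patch of small weight must have $\kappa>k-1$.

\begin{lem}
\label{lem:small}
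There is $\delta_0>0$ such that, for all small $h$, every patch with
$\kappa(S)\leq k-1$ satisfies $\nu(S)\geq\delta_0$.
\end{lem}

\begin{proof}
Consider the boundaries $\gamma$ of the square blocks of faces centered at
$F_0$. At least $1/(Ch)$ of them lie in a fixed compact subset of
$D\setminus\{z_0\}$. They are disjoint, their lengths are at most $C$, and
$\rho\geq1/C$ on them.

For such a $\gamma$, sum $\dv f+\beta$ over the faces of $S$ enclosed by
$\gamma$. The result is $\pm k$, because $z_0$ is the only zero of $u_h$ in
$D$. The edges of $S$ strictly inside $\gamma$ cancel in the sum. Therefore
$k\leq\kappa(S)+c(\gamma\cap\cE(S))$, and so $c(\gamma\cap\cE(S))\geq1$. By
the Cauchy--Schwarz inequality, $\nu(\gamma\cap\cE(S))\geq h/C$. It remains
to add over $\gamma$.
\end{proof}

\section{Removal of vortices}
\label{sec:removal}

The new phase must be single valued modulo $2\pi$, and must take the value
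zero at some prescribed points. To meet these integrality conditions we use
the following form of Khinchine's flatness theorem.

\begin{prop}[Flatness theorem \cite{BLPS99}]
\label{prop:flat}
There is an absolute constant $C_0$ with the following property. Let
$\Lambda$ be a lattice of full rank in a real vector space of dimension at
most $n$, and let $\mathcal K$ be a nonempty compact convex set. Assume
that
\[
  \max_{\mathcal K}y-\min_{\mathcal K}y\geq C_0n^{3/2}
\]
for every nonzero linear functional $y$ which is integer on $\Lambda$. Then
$\mathcal K\cap\Lambda\neq\emptyset$.
\end{prop}

The theorem is usually stated for convex bodies. The version above follows
by applying it to small closed neighborhoods of $\mathcal K$. We put
$T_n=2C_0n^{3/2}$.

Fix a vertex $o$ of $G$ and closed paths $\gamma_1,\dots,\gamma_{2g}$ in
$G$ which generate $H_1(\widehat M;\Z)$. Suppose that $N\geq0$ vertices
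have been \textit{marked}. Let $n=2g+N$, and let
$\gamma_{2g+1},\dots,\gamma_n$ be paths from $o$ to the marked vertices.
Define
\[
  \Gamma x=\big(\langle x,\gamma_1\rangle,\dots,
  \langle x,\gamma_n\rangle\big),\qquad r(S)=\dim\Gamma Z(S),
\]
where $Z(S)$ is the space of the flows supported in $\cE(S)$ with zero
divergence. Clearly $r(S')\leq r(S)\leq n$ if $S'\subset S$. When no vertex
is marked we write $r_0$ for $r$.

\begin{theo}
\label{theo:removal}
Let $w>0$, and let $S$ be a patch with $\nu(S)>0$. Assume that every patch
$S'\subset S$ satisfies
\begin{gather}
  \label{eq:hyp-a}
  \kappa(S')-\kappa(S)\geq\frac{\nu(S)-\nu(S')}{w},\\
  \label{eq:hyp-b}
  \kappa(S')-\kappa(S)\geq T_n\quad\hbox{if }r(S')<r(S).
\end{gather}
Then there is a Lipschitz function $\phi:G\to\C$ such that $|\phi|=1$,
$|\phi'|\leq2|v|$, $\phi'=0$ outside $\cE(S)$, $\phi=1$ at the marked
vertices, and
\begin{equation}
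  \label{eq:gain}
  I(\phi)\leq-\frac{\nu(S)^2}{16\,(\nu(S)+w\kappa(S))}.
\end{equation}
\end{theo}

\begin{proof}
In this proof, sums over edges run over $\cE(S)$ unless otherwise stated,
and flows on $\cE(S)$ are extended by zero. Let $f_S$ be the restriction of
$f$ to $\cE(S)$. Put
\[
  \mu=\mu_S,\qquad W=\nu(S),\qquad H=W+w\kappa(S),\qquad
  b=-\beta-\dv(f-f_S).
\]
Then $|b|\leq\mu$ on $\cF(S)$. Let $X$ be the set of the flows $x$ on
$\cE(S)$ such that
\[
  |x|\leq c,\qquad\dv x=b\quad\hbox{on }\cF(S)\setminus\{F_0\}.
\]
By a \textit{potential} we mean a real function on $\cF(S)$ vanishing at
$F_0$.

For $U\subset\cF(S)\setminus\{F_0\}$, let $\partial U$ be the set of the
edges of $S$ with exactly one side in $U$. Let $\nu[U]$ be the total weight
of those with at least one side in $U$. Deleting the latter edges and the
faces of $U$ gives a patch $S\setminus U$, and \eqref{eq:hyp-a} yields
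\begin{equation}
  \label{eq:xi}
  \xi(U):=c(\partial U)-\mu(U)=\kappa(S\setminus U)-\kappa(S)
  \geq\frac{\nu[U]}w\geq0 .
\end{equation}
For a potential $q\geq0$, with $U_t=\{q>t\}$, we have the coarea formula
\begin{equation}
  \label{eq:coarea}
  \sum c\,|\delta q|-\langle\mu,q\rangle=\int_0^\infty\xi(U_t)\,dt .
\end{equation}

\medskip
\textit{First step.} (A flow which leaves capacity unused)

Let $\pi_e=\nu(e)/c(e)$ if $c(e)>0$. If $c(e)=0$, then $\nu(e)=0$ and we
put $\pi_e=0$. The function
\[
  \mathcal G(x)=\sum\pi_e\big(c(e)-|x(e)|\big)
\]
is concave, and it is nonnegative when $|x|\leq c$. By the minimax theorem,
\begin{equation}
  \label{eq:dual}
  \sup_X\mathcal G=\inf_p\Big(\sum c\max\{\pi_e,|\delta p|\}
  -\langle b,p\rangle\Big),
\end{equation}
where $p$ runs over the potentials and the supremum is $-\infty$ if $X$ is
empty. Let $q=|p|$. By \eqref{eq:coarea}, the expression in parentheses is
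at least
\[
  \Sigma=\int_0^\infty\xi(U_t)\,dt+\sum c\,(\pi_e-|\delta q|)_+ .
\]
Set $\tau=wW/(4H)$, so that $\tau\kappa(S)\leq W/4$. If
$\nu[U_\tau]\geq W/2$, then \eqref{eq:xi} gives
$\Sigma\geq\tau W/(2w)=W^2/(8H)$. Otherwise the edges with $q\leq\tau$ on
both sides have total weight at least $W/2$. Adding the inequality
$\nu(e)\leq c|\delta q|+c(\pi_e-|\delta q|)_+$ over these edges, we find
\[
  \frac W2\leq\int_0^\tau c(\partial U_t)\,dt
  +\sum c\,(\pi_e-|\delta q|)_+\leq\tau\kappa(S)+\Sigma ,
\]
and hence $\Sigma\geq W/4\geq W^2/(8H)$. Thus $X$ is nonempty, and some
$x_*\in X$ satisfies
\begin{equation}
  \label{eq:xstar}
  \mathcal G(x_*)\geq\frac{W^2}{8H}.
\end{equation}

\medskip
\textit{Second step.} (Integrality)

For $x\in X$, the function $\dv(x-f_S)$ does not depend on $x$. It is an
integer on $\cF(S)\setminus\{F_0\}$ by \eqref{eq:quant}, it vanishes
outside $\cF(S)$, and its sum is zero. So it is integer valued. Using a
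spanning forest of the dual graph of $S$, we find an integer flow $x_0$ on
$\cE(S)$ with the same divergence. Put
\[
  Y=\Gamma Z(S),\qquad\Lambda=Y\cap\Z^n,\qquad
  \mathcal K=\{\Gamma(x-f_S-x_0):x\in X\}\subset Y .
\]
The subspace $Y$ is rational, so $\Lambda$ is a lattice of full rank in
$Y$. We claim that every nonzero functional on $Y$ which is integer on
$\Lambda$ has oscillation at least $T_n$ on $\mathcal K$.

Since $\Lambda$ is a direct summand of $\Z^n$, the functional is given by a
vector $y\in\Z^n$. The integer function $\omega=\sum_ly_l\gamma_l$ is not
orthogonal to $Z(S)$. By duality again, the oscillation equals
\begin{equation}
  \label{eq:width}
  \inf_{p,\widetilde p}\Big(\sum c\,\big(|\omega-\delta p|
  +|\omega-\delta\widetilde p|\big)+\langle b,p-\widetilde p\rangle\Big).
\end{equation}
It is enough to consider integer potentials. Indeed, let $t$ be uniformly
distributed in $[0,1)$. Then $\lfloor p+t\rfloor$ is a potential with mean
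$p$, and $\delta\lfloor p+t\rfloor(e)$ takes only the values
$\lfloor\delta p(e)\rfloor$ and $\lceil\delta p(e)\rceil$, between which
$|\omega(e)-\cdot\,|$ is affine. Rounding $p$ and $\widetilde p$ in this
way therefore preserves the expression in \eqref{eq:width} on average.

Let $p,\widetilde p$ be integer potentials, $q=|p-\widetilde p|$ and
$U=\{q\geq1\}$. Let $E$ be the set of the edges of $S\setminus U$ on which
$\omega\neq\delta p$, and let $S'$ be $S\setminus U$ with these edges
deleted. On $\cE(S')$ we have $\omega=\delta p$. So $\omega$ is orthogonal
to $Z(S')$, and $r(S')<r(S)$. The sum
$|\omega-\delta p|+|\omega-\delta\widetilde p|$ is at least $|\delta q|$ on
every edge. On $E$, where $\delta q=0$, it is at least $2$. By
\eqref{eq:coarea}, \eqref{eq:xi} and \eqref{eq:hyp-b}, the expression in
\eqref{eq:width} is at least
\[
  \sum c\,|\delta q|-\langle\mu,q\rangle+2c(E)\geq\xi(U)+2c(E)
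  =\kappa(S')-\kappa(S)\geq T_n .
\]
This proves the claim.

Apply Proposition \ref{prop:flat} to the set
$\frac12\Gamma(x_*-f_S-x_0)+\frac12\mathcal K$. We obtain $x_1\in X$ such
that $x=(x_*+x_1)/2$ satisfies $\Gamma(x-f_S)\in\Z^n$. (If $Y=\{0\}$, any
$x_1\in X$ will do.) By concavity and \eqref{eq:xstar},
$\mathcal G(x)\geq W^2/(16H)$.

\medskip
\textit{Third step.} (The phase)

For $e\in\cE(S)$ write $x(e)=t_ec(e)$ with $|t_e|\leq1$. Define
\[
  \alpha'=t_e|v|-v\quad\hbox{on }e\in\cE(S),\qquad
  \alpha'=0\quad\hbox{on the other edges}.
\]
Then $\int_e\alpha'\,ds=2\pi(x-f_S)(e)$ for every edge. The flow $x-f_S$
has integer sums along the boundaries of the faces and along
$\gamma_1,\dots,\gamma_{2g}$, hence along every closed path. Integrating
from $o$, we get a function $\alpha:G\to\R/2\pi\Z$ which vanishes at the
marked vertices. Let $\phi=e^{i\alpha}$. By \eqref{eq:I2},
\[
  I(\phi)=-\sum\nu(e)(1-t_e^2)\leq-\sum\nu(e)(1-|t_e|)=-\mathcal G(x),
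\]
which gives \eqref{eq:gain}. The other properties of $\phi$ are immediate.
\end{proof}

\section{A partition of the graph}
\label{sec:partition}

The next statement adapts the layers of \cite{Ba94} and the spanning tree
separators of \cite{LT79}, \cite{Ep00}. A path is allowed to be a single
vertex.

\begin{prop}
\label{prop:partition}
Let $S$ be a patch, and let $R\geq1$, $P\geq1$ and $W>0$. Assume that
$\nu(S)\leq W$ and that $\nu(e)\leq W/P$ for every edge. Then there are
Lipschitz functions $\eta_a:G\to[0,1]$, $a\in\Z$, and at most $12(g+1)P$
paths in $G$, with the following properties.
\begin{enumerate}[i)]
\item $\sum_a\eta_a^2=1$ and $\sum_a|\eta_a'|^2\leq v^2/(16R^2)$. Moreover
$\eta_a'=0$ outside $\cE(S)$, and $\eta_a\eta_{a'}=0$ if $|a-a'|\geq2$.
\item Each of the paths $\gamma$ satisfies $c(\gamma\cap\cE(S))\leq2R$.
\item Let $\chi$ be a Lipschitz function vanishing on the paths. Then each
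$\eta_a\chi$ is a sum of Lipschitz functions supported in pairwise disjoint
sets of edges $E$, each with $\nu(E\cap\cE(S))\leq W/P$.
\end{enumerate}
\end{prop}

\begin{proof}
Give $G$ the length element $|v|\,ds/2\pi$ on $\cE(S)$, and zero on the
other edges. Let $d$ be the distance from $o$, and let $\mathcal T$ be a
spanning tree of shortest paths from $o$. Set
\[
  \eta_a=\cos\Big(\frac\pi2\Big(\frac dR-a\Big)\Big)
  \quad\hbox{where }|d-aR|<R,\qquad\eta_a=0\quad\hbox{elsewhere}.
\]
Then i) holds. Let $E_a$ be the set of the edges on which $\eta_a$ is not
identically zero, and let $W_a=\nu(E_a\cap\cE(S))$. Since $c(e)\leq1\leq R$,
an edge belongs to at most three of the sets $E_a$. Hence
$\sum_aW_a\leq3W$. If $W_a\leq W/P$, there is nothing to cut.

Suppose that $W_a>W/P$. Draw auxiliary diagonals which divide the faces
into cells with at most three corners. The edges and diagonals not in
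$\mathcal T$ connect all the cells in the dual graph. Choose among them a
spanning tree $\mathcal T^*$ of the dual graph. By Euler's formula, exactly
$2g$ of them are left over.

Assign the weight of each edge of $E_a\cap\cE(S)$ to an adjacent cell. We
can delete at most $PW_a/W$ cells from $\mathcal T^*$ so that each
remaining component has weight at most $W/P$. To do this, root
$\mathcal T^*$, delete a lowest cell whose subtree has weight greater than
$W/P$, set that subtree aside, and repeat.

Let $\mathcal Z_a$ be the union of the paths in $\mathcal T$ from $o$ to
the corners of the deleted cells and to the ends of the $2g$ leftover
edges. The number of these paths is at most
$3PW_a/W+4g\leq(3+4g)PW_a/W$. From each path we retain the subpath spanned
by the vertices where $|d-aR|<R$, if there are any. Since $d$ is monotone
along the path, this subpath satisfies ii). Adding over $a$, we have
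retained at most $3(3+4g)P\leq12(g+1)P$ paths. If $\chi$ vanishes on them,
then $\eta_a\chi$ vanishes at every vertex of $\mathcal Z_a$.

Let $\mathcal C$ be one of the remaining components of $\mathcal T^*$. Its
boundary modulo $2$ is a cycle. An edge of this cycle which is not in
$\mathcal T$ is either a side of a deleted cell or a leftover edge. A cycle
modulo $2$ is the sum of the fundamental cycles of its edges not in
$\mathcal T$. So all the vertices of the boundary of $\mathcal C$ belong to
$\mathcal Z_a$. It follows that the cells around a vertex outside
$\mathcal Z_a$ all lie in one component. We label the vertex by that
component. Adjacent vertices outside $\mathcal Z_a$ have the same label.

We now partition $E_a$. The edges with an end outside $\mathcal Z_a$ are
grouped by the label of that end. Each edge with both ends in
$\mathcal Z_a$ forms a class of its own. Every class $E$ satisfies
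$\nu(E\cap\cE(S))\leq W/P$. Different classes meet only at vertices of
$\mathcal Z_a$. Therefore the restriction of $\eta_a\chi$ to a class,
extended by zero, is Lipschitz. This proves iii).
\end{proof}

\section{The degree of a zero}
\label{sec:degree}

\begin{theo}
\label{theo:degree}
For every $\varepsilon>0$ there is $C_\varepsilon>0$, depending on
$\varepsilon$ only, with the following property. If an eigenfunction of
\eqref{eq:eigen} associated with $\lambda_j$ has an isolated interior zero
of degree $\pm k$, then
\begin{equation}
  \label{eq:degree}
  k\leq\max\big\{(1+\varepsilon)\Phi,\ C_\varepsilon\,j^9(g+1)^3\big\}.
\end{equation}
\end{theo}

\begin{proof}
We may assume $k\geq1$. For $w>0$ define
\begin{equation*}
  K_w(S)=\frac{\nu(S)}w+\kappa(S)+T_{2g}\,r_0(S),\qquad
  K(w)=\min_SK_w(S).
\end{equation*}
We have $K(w)\leq K(w/2)\leq2K(w)$, and
\begin{equation}
  \label{eq:half}
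  K(w/2)\leq K_w(S)+\frac{\nu(S)}w\quad\hbox{for every patch }S.
\end{equation}
Let $w_l=2^{-l}w_0$. Testing with the full patch, and using
\eqref{eq:weights} and \eqref{eq:quant}, we get
$K(w_0)\leq1+\Phi+2gT_{2g}$. Choose $\ell_*\geq1$, independent of $h$, such
that $w_{\ell_*}\leq\delta_0/k$. By Lemma \ref{lem:small},
$K(w_{\ell_*})\geq k-1$. Let $\ell\leq\ell_*$ be the first index with
$K(w_\ell)\geq k-1$, and put
\[
  \Delta_l=K(w_{l+1})-K(w_l),\qquad0\leq l<\ell .
\]
Then
\begin{equation}
  \label{eq:sum}
  0\leq\Delta_l\leq K(w_l)<k,\qquad
  \sum_{l<\ell}\Delta_l\geq k-2-\Phi-2gT_{2g}.
\end{equation}
We shall bound first each increment and then their sum.

\medskip
\textit{First step.} (One scale)

Let $J=j(g+1)$. We claim that there is an absolute constant $C_2\geq1$ such
that, for small $h$,
\begin{equation}
  \label{eq:onescale}
  \Delta_l\leq\Delta_*:=C_2J^{5/12}k^{5/6}\quad\hbox{for every }l<\ell .
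\end{equation}
Suppose that $\Delta=\Delta_l>\Delta_*$. Let $w=w_l$, let $S$ minimize
$K_w$, and put
\[
  \theta=\frac\Delta k\in\Big[\frac1k,1\Big],\qquad W=wk,\qquad
  R=\frac8\theta,\qquad P=\frac{2^{13}j}{\theta^2}.
\]
Then $\nu(S)\leq W$. The numbers $\theta^2W$ and $W/P$ have a positive
lower bound independent of $h$. So, by \eqref{eq:weights}, Proposition
\ref{prop:partition} applies for small $h$. It provides functions $\eta_a$
and $N\leq12(g+1)P$ paths. Mark one vertex on each path, and let $n=2g+N$.
For an absolute constant $C_1$,
\[
  4RN+nT_n\leq C_1J^{5/2}\theta^{-5}.
\]
We choose $C_2$ with $C_2^6\geq2C_1$. Then $\theta^6k\geq2C_1J^{5/2}$, and
hence
\begin{equation}
  \label{eq:cost}
  4RN+nT_n\leq\frac{\theta k}2=\frac\Delta2 .
\end{equation}

Delete from $S$ the edges of the paths. This increases $\kappa$ by at most
$4RN$. Among the patches contained in the resulting one, let $S^*$ minimize
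$K_w+T_nr$. By \eqref{eq:cost},
\[
  K_w(S^*)\leq K(w)+\frac\Delta2\leq2k .
\]
Thus $\nu(S^*)+w\kappa(S^*)\leq2W$, and \eqref{eq:half} gives
$\nu(S^*)\geq w\Delta/2=\the W/2$. Since $\nu$, $r_0$ and $r$ are
monotone with respect to inclusion, the minimality of $S^*$ implies
\eqref{eq:hyp-a} and \eqref{eq:hyp-b}. Theorem \ref{theo:removal} gives a
function $\phi$ with
\[
  I(\phi)\leq-\frac{\theta^2W}{128}.
\]
This function is constant along each path and equals $1$ at the marked
vertices. So $\chi=\phi-1$ vanishes on the paths. Moreover $|\chi|\leq2$,
$\chi'=0$ outside $\cE(S)$, and
\[
  I(\chi)=I(\phi)-2\im\int_G\rho v\phi'\,d\sigma\leq I(\phi)+2\epsilon_h .
\]
From $\sum_a\eta_a^2=1$ we obtain the usual localization identity
\[
  \sum_aI(\eta_a\chi)=I(\chi)
  +\int_G\rho|\chi|^2\sum_a|\eta_a'|^2\,d\sigma .
\]
The last integral is at most $W/(4R^2)=\theta^2W/256$. For small $h$,
therefore, $\sum_aI(\eta_a\chi)\leq-\theta^2W/512$. Keeping only the even
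or only the odd indices $a$, we get a sum which is at most
\[
  -\frac{\theta^2W}{1024}=-\frac{8jW}P .
\]

Split the functions $\eta_a\chi$ of that parity into pieces $\zeta$, as in
Proposition \ref{prop:partition} iii). The product of two different pieces
is zero. Hence the pieces are orthogonal with respect to $I$, and any sum
of distinct pieces is admissible. A piece is constant on each edge outside
$\cE(S)$, and such an edge contributes nothing to $I(\zeta)$. By
\eqref{eq:I2} it follows that $I(\zeta)\geq-4W/P$.

Discard the pieces with $I(\zeta)\geq0$. Collect the others one at a time,
closing a group as soon as its energy is at most $-4W/P$. Each group has
energy at least $-8W/P$, so we obtain at least $j$ groups. The sums
$\phi_1,\dots,\phi_j$ of the pieces in the first $j$ groups satisfy
\[
  I\Big(\sum_ia_i\phi_i\Big)\leq-\frac{4W}P|a|^2 .
\]
For small $h$ this contradicts Proposition \ref{prop:approx} ii). The claim
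\eqref{eq:onescale} is proved.

\medskip
\textit{Second step.} (Many scales)

Let $\mathcal A=288jk$ and
$\mathcal M=\Delta_*(2\log_2\mathcal A+5)\geq1$. We claim that, for small
$h$,
\begin{equation}
  \label{eq:manyscales}
  \sum_{l<\ell}\Delta_l\leq j\mathcal M .
\end{equation}
Suppose not. We select indices $l_1<\dots<l_j$ as follows. Start with
$n_1=0$. Given $n_i$, let $l_i$ maximize $2^{-l/2}\Delta_l$ over
$n_i\leq l<\ell$, and set
\[
  n_{i+1}=l_i+\big\lceil2\log_2(\mathcal A/\Delta_{l_i})\big\rceil>l_i .
\]
For $n_i\leq l<\min\{n_{i+1},\ell\}$ we have
\[
  \Delta_l\leq2^{(l-l_i)/2}\Delta_{l_i}
  \leq\mathcal A\,2^{-(n_{i+1}-1-l)/2}.
\]
By \eqref{eq:onescale}, the sum of these increments is at most
\[
  \sum_{t=0}^\infty\min\{\Delta_*,\mathcal A2^{-t/2}\}\leq\mathcal M .
\]
So before each of the $j$ selections the remaining increments have sum
greater than $\mathcal M\geq1$. The selection is thus always possible, and
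\begin{equation}
  \label{eq:select}
  \Delta_{l_i}\geq\frac{2^{-\ell_*/2}}{\ell_*},\qquad
  \Big(\frac{w_{l_{i'}}}{w_{l_i}}\Big)^{1/2}
  \leq\frac{\Delta_{l_i}}{\mathcal A}\quad\hbox{for }i<i'.
\end{equation}

Let $S_i$ minimize $K_{w_{l_i}}$, and let $W_i=\nu(S_i)$. By
\eqref{eq:half} and \eqref{eq:sum},
\[
  W_i\geq w_{l_i}\Delta_{l_i},\qquad
  W_i+w_{l_i}\kappa(S_i)\leq kw_{l_i}.
\]
By minimality, $S_i$ satisfies the hypotheses of Theorem
\ref{theo:removal} with no marked vertices. We obtain functions $\phi_i$
with
\[
  I(\phi_i)\leq-e_i^2,\qquad e_i=\frac{W_i}{4(kw_{l_i})^{1/2}} .
\]
By \eqref{eq:select}, $W_i$ and $e_i$ have a positive lower bound
independent of $h$. For $i<i'$ we rewrite \eqref{eq:I} as
\[
  I(\phi_i,\phi_{i'})=\int_G\rho\,\big(\overline{\phi_i'}
  -2\sqrt{-1}\,v\overline{\phi_i}\big)\phi_{i'}'\,d\sigma
  +\sqrt{-1}\int_G\rho v\,(\overline{\phi_i}\phi_{i'})'\,d\sigma .
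\]
The first integrand vanishes outside $\cE(S_{i'})$ and is bounded by
$8\rho v^2$. The function $\overline{\phi_i}\phi_{i'}$ is admissible.
Hence $|I(\phi_i,\phi_{i'})|\leq8W_{i'}+\epsilon_h\leq9W_{i'}$ for small
$h$, and \eqref{eq:select} gives
\[
  \frac{|I(\phi_i,\phi_{i'})|}{e_ie_{i'}}
  \leq\frac{144k}{\Delta_{l_i}}
  \Big(\frac{w_{l_{i'}}}{w_{l_i}}\Big)^{1/2}\leq\frac1{2j}.
\]
Consequently
\[
  I\Big(\sum_ia_i\phi_i\Big)\leq-\sum_ie_i^2|a_i|^2
  +\frac1{2j}\Big(\sum_ie_i|a_i|\Big)^2
  \leq-\frac12\sum_ie_i^2|a_i|^2 .
\]
For small $h$ this again contradicts Proposition \ref{prop:approx} ii), and
\eqref{eq:manyscales} follows.

\medskip
\textit{Third step.} (Conclusion)

Combining \eqref{eq:sum} and \eqref{eq:manyscales}, we arrive at an
inequality in which $h$ no longer appears:
\begin{equation}
  \label{eq:implicit}
  k\leq\Phi+C_3(g+1)^{5/2}
  +C_3\,j^{17/12}(g+1)^{5/12}k^{5/6}\log(2jk).
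\end{equation}
Assume that $k\geq j^9(g+1)^3$. Then
\[
  j\leq k,\qquad(g+1)^{5/2}\leq k^{5/6},\qquad
  j^{17/12}(g+1)^{5/12}\leq k^{17/108},
\]
so that $k\leq\Phi+C_4k^{107/108}\log(2k)$. Choose $C_\varepsilon\geq1$
such that the last term is at most $\varepsilon k/(1+\varepsilon)$ whenever
$k\geq C_\varepsilon$. Then $k\geq C_\varepsilon j^9(g+1)^3$ implies
$k\leq(1+\varepsilon)\Phi$, which proves \eqref{eq:degree}.
\end{proof}

\section{Multiplicity of the eigenvalues}
\label{sec:mult}

\begin{theo}
\label{theo:mult}
For every $\varepsilon>0$ there is $C_\varepsilon>0$, depending on
$\varepsilon$ only, such that for every problem \eqref{eq:eigen} and every
$j\geq1$,
\begin{equation*}
  m_j\leq(2+\varepsilon)\Phi+C_\varepsilon\,j^9(g+1)^3 .
\end{equation*}
\end{theo}

\begin{proof}
Let $E$ be the eigenspace of $\lambda_j$. Let $k_*$ be the integer part of
the right-hand side of \eqref{eq:degree}, with $\varepsilon/2$ in place of
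$\varepsilon$. It is enough to prove that $\dim E\leq2k_*+2$. As in
\cite{Ch76} and \cite{Be80}, we filter $E$ by the order of vanishing at a
point. Here the point has to be chosen generically.

Work in an interior isothermal chart over which $L$ is trivial. The
elements of $E$ are smooth and locally satisfy
$|\Delta u|\leq C(|u|+|Du|)$. By the strong unique continuation theorem
\cite{Ar57}, a nonzero element vanishes to finite order at each point.

Let $E_n(x)$ be the space of the elements vanishing to order at least $n$
at $x$. Let $P_n(x)\simeq E_n(x)/E_{n+1}(x)$ be the space of their Taylor
polynomials of degree $n$. These polynomials are harmonic. Therefore
$\dim P_0(x)\leq1$, and $P_n(x)$ is contained in the complex span of $z^n$
and $\overline z^{\,n}$ for $n\geq1$, where $z$ is the complex coordinate
centered at $x$. An eigenfunction with leading term $z^n$ or
$\overline z^{\,n}$ has an isolated zero of degree $\pm n$. By Theorem
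\ref{theo:degree},
\begin{equation}
  \label{eq:pure}
  z^n\notin P_n(x),\qquad\overline z^{\,n}\notin P_n(x)
  \qquad\hbox{for }n>k_* .
\end{equation}

The functions $x\mapsto\dim E_n(x)$ are upper semicontinuous, and near a
given point they vanish for all large $n$. So there is a nonempty open set
on which they are all constant. On this set the spaces $E_n(x)$ form smooth
vector bundles. Fix $x$ in it.

Given $p\in P_n(x)$, $n\geq1$, choose a smooth family $u_y\in E_n(y)$ such
that $u_x$ has Taylor polynomial $p$. Differentiate the identities
\[
  (\partial^\alpha u_y)(y)=0,\qquad|\alpha|\leq n-1,
\]
with respect to $y_i$, at $y=x$. We find that
$\partial_{y_i}u_y|_{y=x}$ belongs to $E_{n-1}(x)$ and has Taylor
polynomial $-\partial_ip$. Hence $\partial_zp$ and
$\partial_{\overline z}p$ belong to $P_{n-1}(x)$.

It follows that, if $n\geq2$ and $P_n(x)\neq\{0\}$, then $P_{n-1}(x)$
contains $z^{n-1}$ or $\overline z^{\,n-1}$. By \eqref{eq:pure},
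$P_n(x)=\{0\}$ for $n\geq k_*+2$, and $\dim P_{k_*+1}(x)\leq1$. Thus
\[
  \dim E=\sum_{n\geq0}\dim P_n(x)\leq1+2k_*+1 . \qedhere
\]
\end{proof}

\begin{rem}
\label{rem:sharp}
On the round sphere, take the line bundle of degree $d\geq1$ with constant
curvature, and $V=0$. Then $\Phi=d$, and the first eigenspace consists of
the holomorphic sections. It has dimension $d+1$ and contains a section
with a zero of degree $d$. So the factor $1+\varepsilon$ in Theorem
\ref{theo:degree} cannot be replaced by a number smaller than $1$, and the
growth in $\Phi$ in Theorem \ref{theo:mult} has the correct order. Our
proof does not decide whether the factor $2+\varepsilon$ can be lowered, or
whether the dependence on $j$ and $g$ is linear, as it is without a field.
\end{rem}

\section{Appendix}
\label{sec:appendix}

Here we prove Proposition \ref{prop:approx}. In each triangle write the
area element as $\mathfrak a\,dx_1dx_2$, and define
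\[
  Q_h(\psi,\chi)=\int_G\Big(\langle\nabla_s\psi,\nabla_s\chi\rangle
  +\frac12(V-\lambda)\,\mathfrak a\,\langle\psi,\chi\rangle\Big)d\sigma .
\]
Call a sequence of Lipschitz functions $\phi_h$ on $G_h$, $h\to0$,
\textit{bounded} if $|\phi_h|\leq C$ and $|\phi_h'|\leq C|v|$. Linear
combinations, products and conjugates of bounded sequences are bounded.

\medskip
\textit{First step.} (Compactness)

Let $\phi_h$ be bounded and $\psi_h=u_h\phi_h$. Since
$|u_h||v|\leq|\nabla_su_h|$, both $\psi_h$ and $\nabla_s\psi_h$ are
uniformly bounded on $G_h$.

Take $x,y\in G_h$ and a shortest curve in $M$ joining them. Consider the
faces in $M$ whose closures meet this curve. Their boundaries form a
connected subset of $G_h$, which contains $x$ and $y$ and lies within
distance $Ch$ of the curve. The length of $G_h$ in a ball of radius $h$ is
at most $Ch$. So this subset has length at most
$C(\operatorname{dist}(x,y)+h)$. Embedding $L$ in a trivial bundle, we
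deduce that
\[
  |\psi_h(x)-\psi_h(y)|\leq C\big(\operatorname{dist}(x,y)+h\big).
\]
Every point of $M$ is within distance $Ch$ of $G_h$. By the Arzel\`a--Ascoli
argument, there is a Lipschitz section $\psi$ on $M$ such that
$\sup_{G_h}|\psi_h-\psi|\to0$ along a subsequence. Since $|\psi|\leq C|u|$,
the section $\psi$ belongs to the domain of $Q$ for either boundary
condition.

\medskip
\textit{Second step.} (Convergence of the forms)

In each triangle, the restriction of $d\sigma$ to the horizontal edges
converges weakly to $dx_1dx_2$. Integrating by parts along the grid lines,
we see that on these edges $\nabla_s\psi_h\,d\sigma$ converges to
$\nabla_1\psi\,dx_1dx_2$ in the sense of distributions. Because
$\nabla_s\psi_h$ is bounded, the convergence also holds against sections
continuous on the closed triangle. The same is true for the vertical edges
and $\nabla_2\psi$. The Dirichlet integral is conformally invariant, and
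$u_h\to u$ in $C^1$. Therefore, along the subsequence,
\begin{equation}
  \label{eq:limits}
  Q_h(u_h,\psi_h)\to Q(u,\psi)=0,\qquad
  \liminf Q_h(\psi_h,\psi_h)\geq Q(\psi).
\end{equation}
For the second assertion, use
$|\nabla_s\psi_h|^2\geq2\re\langle\zeta,\nabla_s\psi_h\rangle-|\zeta|^2$
with $\zeta$ continuous, and let $\zeta$ tend to $\nabla_1\psi$,
respectively $\nabla_2\psi$, in $L^2$.

Every subsequence of a bounded sequence is bounded. Hence
\begin{equation}
  \label{eq:null}
  Q_h(u_h,u_h\phi_h)\to0\quad\hbox{for every bounded sequence }\phi_h .
\end{equation}

\medskip
\textit{Third step.} (Proof of i) and ii))

If $\phi_h$ is real, then
\[
  \im Q_h(u_h,u_h\phi_h)=-\int_G\rho v\phi_h'\,d\sigma .
\]
Applying \eqref{eq:null} to the real and imaginary parts of an arbitrary
sequence of admissible functions, we obtain i).

Next, expanding $|\nabla_s(u_h\phi)|^2$ gives the identity
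\begin{equation}
  \label{eq:ground}
  Q_h(u_h\phi,u_h\phi)=I(\phi)+\re Q_h\big(u_h,u_h|\phi|^2\big).
\end{equation}
Suppose that ii) fails for some $\varkappa>0$ along a sequence $h\to0$,
with functions $\phi_{1,h},\dots,\phi_{j,h}$. Pass to a subsequence on
which each $u_h\phi_{i,h}$ converges to a section $\psi_i$. By
\eqref{eq:limits}, \eqref{eq:null} and \eqref{eq:ground},
\[
  Q\Big(\sum_ia_i\psi_i\Big)\leq\liminf I\Big(\sum_ia_i\phi_{i,h}\Big)
  \leq-\varkappa|a|^2\quad\hbox{for every }a\in\C^j .
\]
Thus $\psi_1,\dots,\psi_j$ are linearly independent, and $Q$ is negative
definite on their span. This is impossible, because $\lambda=\lambda_j$.
\qed

\begin{thebibliography}{HHOO99}

\bibitem[Ar57]{Ar57}
N. Aronszajn, A unique continuation theorem for solutions of elliptic
partial differential equations or inequalities of second order, Journal de
Math\'ematiques Pures et Appliqu\'ees 36 (1957) 235--249.

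\bibitem[Ba94]{Ba94}
B.S. Baker, Approximation algorithms for NP-complete problems on planar
graphs, Journal of the ACM 41 (1994) 153--180.

\bibitem[BLPS99]{BLPS99}
W. Banaszczyk, A.E. Litvak, A. Pajor, S.J. Szarek, The flatness theorem for
nonsymmetric convex bodies via the local theory of Banach spaces,
Mathematics of Operations Research 24 (1999) 728--750.

\bibitem[Be80]{Be80}
G. Besson, Sur la multiplicit\'e de la premi\`ere valeur propre des
surfaces riemanniennes, Annales de l'Institut Fourier 30 (1980) 109--128.

\bibitem[BCC98]{BCC98}
G. Besson, B. Colbois, G. Courtois, Sur la multiplicit\'e de la premi\`ere
valeur propre de l'op\'erateur de Schr\"odinger avec champ magn\'etique sur
la sph\`ere $S^2$, Transactions of the American Mathematical Society 350
(1998) 331--345.

\bibitem[Ch76]{Ch76}
S.Y. Cheng, Eigenfunctions and nodal sets, Commentarii Mathematici
Helvetici 51 (1976) 43--55.

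\bibitem[CT93]{CT93}
Y. Colin de Verdi\`ere, N. Torki, Op\'erateur de Schr\"odinger avec champ
magn\'etique, S\'eminaire de Th\'eorie Spectrale et G\'eom\'etrie 11
(1992--1993) 9--18.

\bibitem[Ep00]{Ep00}
D. Eppstein, Diameter and treewidth in minor-closed graph families,
Algorithmica 27 (2000) 275--291.

\bibitem[Er02]{Er02}
L. Erd\H{o}s, Spectral shift and multiplicity of the first eigenvalue of
the magnetic Schr\"odinger operator in two dimensions, Annales de
l'Institut Fourier 52 (2002) 1833--1874.

\bibitem[FF62]{FF62}
L.R. Ford, D.R. Fulkerson, \textit{Flows in Networks}, Princeton University
Press, Princeton, 1962.

\bibitem[HHOO99]{HHOO99}
B. Helffer, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, M.P. Owen, Nodal
sets for groundstates of Schr\"odinger operators with zero magnetic field
in non simply connected domains, Communications in Mathematical Physics 202
(1999) 629--649.

\bibitem[Ko14]{Ko14}
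G. Kokarev, On multiplicity bounds for Schr\"odinger eigenvalues on
Riemannian surfaces, Analysis \& PDE 7 (2014) 1397--1420.

\bibitem[Kr93]{Kr93}
N. Korevaar, Upper bounds for eigenvalues of conformal metrics, Journal of
Differential Geometry 37 (1993) 73--93.

\bibitem[LT79]{LT79}
R.J. Lipton, R.E. Tarjan, A separator theorem for planar graphs, SIAM
Journal on Applied Mathematics 36 (1979) 177--189.

\bibitem[Na88]{Na88}
N.S. Nadirashvili, Multiple eigenvalues of the Laplace operator,
Mathematics of the USSR-Sbornik 61 (1988) 225--238.

\bibitem[Se02]{Se02}
B. S\'evennec, Multiplicity of the second Schr\"odinger eigenvalue on
closed surfaces, Mathematische Annalen 324 (2002) 195--211.

\end{thebibliography}

\end{document}
```

Erratum: in the first step of the proof of Theorem 6.1, `\the W/2` should be `\theta W/2`, so that the bound reads $\nu(S^*)\geq w\Delta/2=\theta W/2$.
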